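\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathfrak p}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Nm}{N}

\begin{document}

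\title[The congruence kernel in $\Sp(n,1)$]
{Involutions, Supersingular Loci\\ and the Congruence Kernel of Lattices in $\Sp(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n\ge 3$ the congruence kernel of every lattice in $\Sp(n,1)$
is topologically generated by involutions. Thus the congruence subgroup problem
for these rank one lattices has an affirmative answer for quotients of odd order.
The proof reduces complex hyperbolic threefolds inside the quaternionic manifold
modulo a ramified prime, and compares their fundamental groups with $p$-adic
lattices of rank two. As applications, these lattices are not good in the sense
of Serre, and the Grothendieck closure of a torsion-free congruence subgroup has
torsion.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The congruence kernel of an arithmetic group is the kernel of the map from its
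profinite completion onto its congruence completion. In real rank one, the model
is the following classical result \cite{Me}.

\begin{thm*}[Melnikov]
The congruence kernel of $\SL_2(\Z)$ is a free profinite group of countably
infinite rank.
\end{thm*}

Serre \cite{Ser} conjectured that the congruence kernel is infinite for every
arithmetic lattice in a simple Lie group of rank one. In $\SO(n,1)$ and
$\SU(n,1)$ the usual way to prove this is to find a congruence subgroup which maps
onto $\Z$ (see \cite{Mi}, \cite{Ka}, \cite{Lub2}). Such a subgroup has
non-congruence quotients of $\ell$-power order for every prime $\ell$.

For $\Sp(n,1)$, $n\ge2$, property $(T)$ closes this route. All lattices there are
arithmetic and super-rigid (\cite{Cor}, \cite{GS}), so they resemble lattices of
higher rank. On the other hand the uniform ones are hyperbolic groups, and the
higher rank methods do not apply to them. The congruence kernel has a quotient
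of order two, coming from the metaplectic group \cite{PR1}. We know of no
restriction in the literature on which finite groups can be its quotients.
Lubotzky and Venkataramana \cite{LV} end their paper with the congruence subgroup
problem for these lattices, which governs their Grothendieck closure. Its link
with the residual finiteness of hyperbolic groups is explained in \cite{Lub3}.

Our main result says that this kernel is very far from being free. An
\emph{involution} is an element of order two.

\begin{thm}\label{main}
Let $n\ge3$. The congruence kernel of every lattice in $\Sp(n,1)$, uniform or
not, is topologically generated by involutions. In particular, each of its finite
quotients is generated by involutions.
\end{thm}

We apply Theorem \ref{main} in two directions.

\subsection*{Quotients of odd order}
The non-congruence $\ell$-groups found in the real and complex cases do not
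exist in the quaternionic case when $\ell$ is odd.

\begin{cor}\label{odd}
Let $\Ga$ be a congruence lattice in $\Sp(n,1)$, $n\ge3$, and let
$\overline\Ga$ be its congruence completion.
\begin{enumerate}[(i)]
\item Every normal subgroup of odd index in $\Ga$ is a congruence subgroup.
\item For every odd prime $\ell$, the pro-$\ell$ completion of $\Ga$ is
$\ell$-adic analytic.
\item The kernel of $\Ga^{ab}\to\overline\Ga^{\,ab}$ is an elementary abelian
$2$-group.
\end{enumerate}
\end{cor}

Because of the metaplectic quotient, the word ``odd'' cannot be removed from (i).

\subsection*{Goodness and Grothendieck closure}
A group $\Ga$ is \emph{good} if $H^i(\widehat\Ga,M)\to H^i(\Ga,M)$ is bijective
for all $i$ and all finite modules $M$. Let $Cl_\Z(\Ga)$ denote the Grothendieck
closure of $\Ga$ (\cite{Gro}, \cite{Lub1}, \cite{LV}). It consists of the
elements of $\widehat\Ga$ which preserve $M\subset\widehat M$ for every integral
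representation $M$ of $\Ga$.

\begin{cor}\label{good}
Let $n\geq 3$.
\begin{enumerate}[(i)]
\item No lattice in $\Sp(n,1)$ is good.
\item If $\Ga$ is a torsion-free congruence lattice in $\Sp(n,1)$, then
$Cl_\Z(\Ga)=C\rtimes\Ga$, where $C$ is a non-trivial profinite group
topologically generated by involutions.
\end{enumerate}
\end{cor}

\subsection*{Complex hyperbolic threefolds}
The source of the involutions is the following result on lattices in $\SU(3,1)$.
These lattices do have infinite congruence kernel, so the condition on the level
at $p$ is essential.

\begin{prop}\label{ball}
Let $L$ be a CM field with maximal totally real subfield $K$. Let $W$ be a
$4$-dimensional hermitian space over $L$, of signature $(3,1)$ at one real place
$v_0$ of $K$ and definite at the others, and put $H=\SU(W)$. Let $p$ be an odd
prime which splits completely in $K$. Assume that one prime $\p\mid p$ of $K$
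ramifies in $L$, that $W$ has Witt index one at $\p$, and that the other primes
above $p$ split in $L$. Let $P\subset\prod_{v\mid p}H(K_v)$ be the stabilizer of
a self-dual lattice. For a compact open subgroup $U^p$ of $H(\A_f^p)$ put
\[\Ga(U^p)=H(K)\cap(P\times U^p).\]
Let $\rho':\Ga(U^p)\to F'$ be a homomorphism to a finite group of order prime to
$p$, and let $\theta:F'\to F$ be a homomorphism which kills every involution.
Then $\theta\rho'$ is trivial on $\Ga(U_1^p)$ for some open subgroup
$U_1^p\subset U^p$.
\end{prop}

Here is an outline of the proofs. The threefold attached to $\Ga(U^p)$ has a
model over the $p$-adic integers with only isolated singularities, and their
local fundamental groups have order at most two. So the cover defined by
$\theta\rho'$ extends to an \'etale cover of the special fibre. The supersingular
locus there is an ample divisor. It is also the quotient of a simply connected
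scheme by a $p$-adic arithmetic group of \emph{rank two}, for which the
congruence subgroup property is known. This gives Proposition \ref{ball}.

A single lattice in $\SU(3,1)$ offers only finitely many such primes $p$. A
lattice in $\Sp(n,1)$, however, meets groups $\SU(3,1)$ for all the CM fields
inside a quaternion algebra, so $p$ can be chosen after the finite quotient is
given. We show that these subgroups move a fixed vector anywhere in its orbit,
and this forces the centrality of the congruence kernel modulo its involutions.

The comparison of the fundamental group of a Shimura variety modulo $p$ with a
$p$-arithmetic group, through the supersingular points, goes back to Ihara
\cite{Ih}. The use of ampleness to prove connectedness of special loci follows
Oort \cite{Oo}. We rely on the local results of Pappas \cite{Pa} and of Rapoport,
Terstiege and Wilson \cite{RTW}. The passage from the stabilizer of a vector to
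centrality is Kneser's method \cite{Kn}, as developed by Rapinchuk and Tomanov
(see \cite[\S9.5]{PlR}).

We do not decide whether the congruence kernel is finite, and the proof does not
cover $n=2$.

\section{Preliminaries on Quaternionic Unitary Groups}

\subsection{The groups}
Let $K$ be a totally real field and $B$ a totally definite quaternion algebra
over $K$, with reduced norm $\Nm$. Let $V$ be a right $B$-space of dimension
$n+1\ge4$ with a hermitian form $h$, so that $h(ua,u'b)=\bar a\,h(u,u')\,b$.
Assume that $h$ has signature $(n,1)$ at one real place $v_0$ and is positive
definite at the others. The unitary group $G$ of $h$ is simply connected of type
$C_{n+1}$. By \cite{Cor} and \cite{GS}, every lattice in $\Sp(n,1)$ is
commensurable with a conjugate of an arithmetic subgroup of such a group.

Put $q(u)=h(u,u)$. This is a quadratic form in $4(n+1)$ variables over $K$, and
it represents $1$. We fix $x\in V$ with $q(x)=1$ and write $G_x$ for its
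stabilizer. We also fix a maximal order $\cB\subset B$ and a $\cB$-lattice
$\La\subset V$ containing $x$.

Let $L\subset B$ be a quadratic extension of $K$; it is a CM field. We call an
$L$-subspace $W\subset V$ \emph{complex} if $h(W,W)\subset L$ and $h$ is
non-degenerate on $W$. Equivalently, $W$ is the $L$-span of pairwise orthogonal
vectors on which $q\ne0$. Then $\SU(W)$ is a $K$-subgroup of $G$, acting
$B$-linearly on $WB$ and trivially on $W^\perp$. We use the same language over
$K_v$, where $L$ may be any quadratic \'etale algebra.

\subsection{The congruence kernel}
Let $\A_f$ be the ring of finite ad\`eles of $K$, and let $\widehat G$ be the
completion of $G(K)$ in the arithmetic topology. By strong approximation there is
an exact sequence
\[1\longrightarrow C\longrightarrow\widehat G\overset{\pi}\longrightarrow
G(\A_f)\longrightarrow1 ,\]
and $C$ is the congruence kernel. For a compact open subgroup $U\subset G(\A_f)$,
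the congruence subgroup $\Ga_U=G(K)\cap U$ has profinite completion
$\pi^{-1}(U)$ and congruence completion $U$. We need three known facts.

\begin{enumerate}[(F1)]
\item Every non-central normal subgroup of $G(K)$ equals $G(K)$
\cite[Theorem 9.5]{PlR}.
\item For a finite set $S$ of places containing the real ones, let $M(S,G)$ be
the metaplectic kernel. It classifies the topological central extensions of
$G(\A^S)$ by $\R/\Z$ which split over $G(K)$. It is trivial if $S$ contains a
finite place, and has order two otherwise \cite{PR1}. By (F1), the largest
quotient of $C$ on which $\widehat G$ acts trivially therefore has order two
(see \cite{PR2}).
\item Let $H'$ be the special unitary group of a hermitian space of dimension at
least $4$ over a quadratic extension of $K$. If $S$ contains a finite place and
$H'$ has $S$-rank at least $2$, then every $S$-arithmetic subgroup of $H'$ is a
congruence subgroup (\cite[Theorems 9.5 and 9.24]{PlR}, together with \cite{PR1}).
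\end{enumerate}

Let $C^+$ be the closed subgroup of $C$ generated by the involutions. It is
normal in $\widehat G$. Our goal is to show that $C^+=C$.

\begin{lemma}\label{lift}
Let $\varphi:C\to F$ be a continuous surjection onto a finite group, trivial on
$C^+$. Then there are a compact open subgroup $U_0\subset G(\A_f)$, a finite group
$F'$, and continuous homomorphisms
\[\pi^{-1}(U_0)\overset{\rho'}\longrightarrow F'\overset{\theta}\longrightarrow F\]
such that $\theta$ kills every involution and $\rho=\theta\rho'$ extends
$\varphi$.
\end{lemma}

\begin{proof}
Let $N$ run through the open normal subgroups of a compact open subgroup of
$\widehat G$ containing $C$. The sets
$\{c\in C:\varphi(c)\neq1,\ c^2\in N\}$ are compact and have empty intersection,
so one of them is empty. For this $N$ take $U_0=\pi(N)$ and
$F'=NC/N=C/(C\cap N)$, and let $\theta$ be induced by $\varphi$.
\end{proof}

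\section{The Supersingular Locus at a Ramified Prime}

In this section we prove Proposition \ref{ball}, and we use its notation. We are
free to shrink $U^p$.

\subsection{The integral model}
Let $k=\overline{\mathbb F}_p$, and let $\breve\Z_p$ be its ring of Witt vectors.
Identify $\mathbb C$ with an algebraic closure of $\breve\Z_p[1/p]$ in such a way
that $v_0$ induces $\p$. Let $\cO\subset\mathbb C$ be the ring of integers of a
finite extension of $\breve\Z_p[1/p]$, which we enlarge when necessary. Write
$L_\p=\Q_p(j)$, where $j^2$ is a uniformizer of $\Q_p$.

Choose $\kappa\in L$ with $\bar\kappa=-\kappa$ which generates the inverse
different at the primes above $p$. The alternating form
$\mathrm{tr}_{L/\Q}(\kappa h)$ on $W$ defines a Shimura datum of PEL type. Its
group $\mathbf G$ consists of the unitary similitudes with rational multiplier.
We may assume that $U^p=H(\A_f^p)\cap\mathbf U^p$ for a small neat compact open
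subgroup $\mathbf U^p$. A rational similitude which has positive multiplier and
preserves a lattice has multiplier $1$, and its determinant is a root of unity.
By neatness, then, the quotient of the complex $3$-ball by $\Ga(U^p)$ is a
connected component of the Shimura variety.

Consider the moduli scheme of abelian schemes $A$ with an action of the integers
of $L$, a polarization of degree prime to $p$ and a $\mathbf U^p$-level structure
\cite[Chapter 6]{RZ}, with the wedge condition of \cite{Pa} imposed at $\p$. For
$v\mid p$, $v\ne\p$, the signature is definite. Hence $A[v^\infty]$ is the
product of an \'etale and a multiplicative group, and it contributes no
deformations. The remaining factor $\cG=A[\p^\infty]$ is principally polarized of
dimension $4$, with an action of $\Z_p[j]$ of signature $(3,1)$. In
characteristic $p$ the wedge condition says that $j$ has rank at most one on
$\Lie\cG$.

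Let $\cX$ be the connected component over $\cO$ whose complex fibre is our ball
quotient, and let $X$ be its special fibre. We use the following facts.

\begin{enumerate}[(a)]
\item (\cite[Theorem 4.5 and its proof]{Pa}.) The scheme $\cX$ is flat over
$\cO$, and it is smooth outside finitely many points of $X$. Near these points it
is modelled on the scheme of symmetric $4\times 4$ matrices of rank at most one
and trace $\pm2j$. Writing such a matrix as $(t_it_l)$, we see that the completed
local ring is the ring of invariants of $t\mapsto-t$ in
\[\widetilde R=\cO[[t_1,\dots,t_4]]/(t_1^2+\dots+t_4^2\mp2j).\]
In particular $\cX$ and $X$ are normal.
\item (\cite{Lan}.) The scheme $\cX$ is open in a normal projective $\cO$-scheme
$\cX^*$, the complement is finite over $\cO$, and the Hodge bundle $\omega$
extends to an ample line bundle on $\cX^*$. The complement is empty unless $K=\Q$.
\item (\cite[Introduction, \S I.2]{GK}; also \cite{Box}.) On the closure of each
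Ekedahl--Oort stratum of the Siegel moduli space there is a section of a positive
power of $\omega$ whose non-vanishing locus is that stratum.
\end{enumerate}

\begin{lemma}\label{irred}
If $\cY\to\cX$ is a connected finite \'etale cover, then its special fibre $Y$ is
irreducible.
\end{lemma}

\begin{proof}
Let $\cY^*$ be the normalization of $\cX^*$ in $\cY$. It is connected and proper
over $\cO$, so its special fibre is connected. At a closed point, the completed
local ring of $\cY^*$ is a domain of dimension $4$. By Grothendieck's
connectedness theorem \cite[XIII, 2.1]{SGA2}, the punctured spectrum of its
quotient by a uniformizer of $\cO$ is connected. So the special fibre stays
connected when finitely many points are removed. Thus $Y$ is connected, and it is
normal by (a).
\end{proof}

\begin{lemma}\label{extend}
After enlarging $\cO$, the $F$-torsor on $\cX_{\mathbb C}$ defined by
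$\theta\rho'$ extends to a finite \'etale $F$-torsor on $\cX$.
\end{lemma}

\begin{proof}
We may assume that the $F'$-torsor defined by $\rho'$ is defined on the generic
fibre of $\cX$. As $p\nmid|F'|$, it is tamely ramified along the reduced divisor
$X$. By Abhyankar's lemma it becomes unramified there when $\cO$ is enlarged. By
Zariski--Nagata purity it then extends over the smooth locus of $\cX$.

Consider a singular point. The ring $\widetilde R$ is a complete intersection of
dimension $4$ with residue field $k$, so its punctured spectrum is simply
connected \cite[X, 3.4]{SGA2}. The involution $t\mapsto-t$ acts freely on this
punctured spectrum. Hence the local monodromy group of the $F'$-torsor at the
singular point has order at most two, and $\theta$ kills it. The associated
$F$-torsor is therefore trivial on the punctured formal neighbourhood of the
point. Since $\cX$ is normal, it extends over the point.
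\end{proof}

\subsection{The supersingular locus}
Let $D\subset X$ be the closed set where $\cG$ is supersingular. It is not empty.
Indeed, a negative line in $W$ gives a point at which $A$ is isogenous to a
product of abelian varieties with complex multiplication by $L$. Since $\p$ does
not split in $L$, the reduction of this point lies in $D$.

The self-quasi-isogenies of a point of $D$ form the similitude group of a totally
definite $4$-dimensional hermitian space $W'$ over $L$. It is locally similar to
$W$ at the finite places other than $\p$. The discriminants of $W$ and $W'$
differ in sign at $v_0$ and agree at the other real places. By the product
formula they differ at $\p$. So $W'_\p$ is split, and $H'=\SU(W')$ has rank two
at $\p$.

Let $\cN$ be the reduced scheme underlying the Rapoport--Zink space of $\cG$,
for quasi-isogenies of height zero. Its structure is known.

\begin{enumerate}[(a)]\setcounter{enumi}{3}
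\item (\cite[Theorems 1.1, 1.2 and \S3]{RTW}.) The scheme $\cN$ is the locally
finite union of closed subvarieties $\cN_M$, indexed by the lattices
$M\subset W'_\p$ with $jM\subset M^\vee\subset M$. The intersection
$\cN_M\cap\cN_{M'}$ is $\cN_{M\cap M'}$ if $M\cap M'$ is such a lattice, and is
empty otherwise. The order complex of these lattices is a subdivision of the
Bruhat--Tits building of $H'(K_\p)$. The space $T=(M/M^\vee)\otimes k$ is
symplectic of dimension $2d$, with $d\le 2$, and $\cN_M$ is the variety of
Lagrangian subspaces $I\subset T$ with $\dim(I\cap\Fr I)\ge d-1$.
\item (\cite[Theorem 6.30]{RZ}.) Each connected component of $D$ is a quotient
$\Delta\backslash\cN$, compatibly with change of the level $\mathbf U^p$. By
neatness, as above, $\Delta$ lies in $H'(K)$. It is the intersection of $H'(K)$
with the product of $H'(K_\p)$, of a group $\SL_4(\Z_p)$ for each other prime
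above $p$, and of a conjugate of $\mathbf U^p$.
\end{enumerate}
In particular $D$ is proper of dimension two, and $\Delta$ is an $S$-arithmetic
group of $S$-rank two, where $S$ consists of $\p$ and the real places.

\begin{lemma}\label{hasse}
The set $D$ is the zero locus of a section of a positive power of $\omega$ on
$X$.
\end{lemma}

\begin{proof}
Let $\mathbf M$ be the Dieudonn\'e module of $\cG$ at a point of $X(k)$, with
Verschiebung $\mathbf V$, and let $\mathbf N=\mathbf M[1/p]$. Then $\mathbf N$ is
a $4$-dimensional hermitian space over $L_\p\otimes\breve\Z_p$. A suitable unit
multiple $\tau$ of $j\mathbf V^{-1}$ is a Frobenius-semilinear unitary operator
on it \cite[\S2]{RTW}. Normalize valuations so that $j$ has valuation $1$. By the
wedge condition, $\mathbf M$ and $\tau\mathbf M$ are equal or in relative
position $(1,0,0,-1)$. By Mazur's inequality the slopes of $\tau$ are
\[(0,0,0,0),\qquad(\tfrac12,\tfrac12,-\tfrac12,-\tfrac12)\qquad\text{or}\qquad
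(1,0,0,-1).\]
The first case occurs exactly on $D$.

We claim that the second case does not occur. The $\tau$-invariants in
$\bigwedge^4\mathbf N$ form a hermitian line over $L_\p$. Its class in
$\Q_p^\times/\Nm L_\p^\times$ is determined by the Kottwitz invariant of
$\mathbf N$, so it is constant on the connected scheme $X$ \cite[\S3]{RR}. On $D$
it is the determinant of the split space $W'_\p$, and so is trivial.

Now suppose that the slopes are $\pm\frac12$. Then $\mathbf N$ is the sum of two
isotropic planes in duality. Choose a basis $e_1,e_2$ of the plane of slope
$\frac12$ with $\tau(e_1\wedge e_2)=j\,e_1\wedge e_2$, and let $f_1,f_2$ be the
dual basis of the other plane. As $\bar j=-j$, we have
$\tau(f_1\wedge f_2)=-j^{-1}f_1\wedge f_2$. So the vector
$\delta=e_1\wedge e_2\wedge f_1\wedge f_2$, which has norm $1$, satisfies
$\tau\delta=-\delta$. An invariant vector is $\lambda\delta$, where
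$\lambda\in\breve\Z_p^\times$ is negated by Frobenius. Its norm $\lambda^2$ is a
non-square unit of $\Z_p$, which is not a norm from $L_\p$. This proves the claim.

At a point of $X\smallsetminus D$ we therefore have
$\cG=\cG^{\mathrm{et}}\times\cG^{\mathrm{mult}}\times\cG_0$, where the first two
factors have height $2$. The element $j$ has rank one on
$\Lie\cG^{\mathrm{mult}}$, so it kills $\Lie\cG_0$. Hence
$\mathbf V\mathbf M_0=j\mathbf M_0$ for the Dieudonn\'e module $\mathbf M_0$ of
$\cG_0$, and $\cG_0$ is superspecial. It follows that $X\smallsetminus D$ maps
into a single Ekedahl--Oort stratum of the Siegel space. The irreducible variety
$X$ maps into the closure of this stratum. The $p$-rank is smaller on $D$, so $D$
maps to its boundary. Now pull back the section given by (c).
\end{proof}

\begin{lemma}\label{lefschetz}
If $\cY\to\cX$ is a connected finite \'etale cover, then the preimage of $D$ in
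$\cY$ is connected.
\end{lemma}

\begin{proof}
Let $Y^\nu$ be the normalization of the closure of $Y$ in $\cY^*$. By Lemma
\ref{irred} it is an irreducible normal projective threefold. The set
$Y^\nu\smallsetminus Y$ is finite and $\omega$ is ample on $Y^\nu$. The section
of Lemma \ref{hasse} extends to $Y^\nu$ by normality. Its zero locus is an ample
divisor, hence connected, and has no isolated points. Since $D$ is proper, this
zero locus is the preimage of $D$.
\end{proof}

\begin{lemma}\label{simply}
Every finite \'etale cover of $\cN$ is trivial.
\end{lemma}

\begin{proof}
We first show that each $\cN_M$ is connected and simply connected. For $d=0,1$ it
is a point or a projective line. For $d=2$ put
\[Z=\{[u]\in\mathbb P(T):\langle u,\Fr u\rangle=0\},\qquad
\widetilde Z=\{([u],I)\in Z\times\cN_M: u\in I,\ \Fr u\in I\}.\]
Here $Z$ is a smooth surface of degree $p+1$ in $\mathbb P^3$, so it is simply
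connected. The fibre of $\widetilde Z$ over $[u]$ is a projective line if $[u]$
is rational, and a point otherwise. The fibre over $I$ is
$\mathbb P(I\cap\Fr^{-1}I)$, again a line or a point. A proper surjection with
connected and simply connected geometric fibres induces an equivalence on finite
\'etale covers, by proper base change. So $\cN_M$ is connected and simply
connected.

Given a cover of $\cN$, its sets of sections over the varieties $\cN_M$ thus form
a local system on the order complex of the lattices $M$. This complex is
contractible, so the local system is constant. By the intersection rule in (d), a
compatible family of sections glues to a section over $\cN$.
\end{proof}

We now prove Proposition \ref{ball}.

\begin{proof}
Let $\cY\to\cX$ be the $F$-torsor of Lemma \ref{extend}. By Lemma
\ref{lefschetz}, applied to $\cX$ itself, $D$ is connected. So
$D=\Delta\backslash\cN$. By Lemma \ref{simply}, the restriction of $\cY$ to $D$
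is defined by a homomorphism $\chi:\Delta\to F$. We may replace $F$ by
$\theta(F')$, so $p\nmid|F|$.

By (F3), $\chi$ extends to the congruence completion of $\Delta$. It is trivial
on the factors $\SL_4(\Z_p)$, since these are generated by pro-$p$ groups. Hence
there is an open normal subgroup $\mathbf U_1^p\subset\mathbf U^p$ such that
$\chi$ is trivial on the subgroup of $\Delta$ of level $\mathbf U_1^p$.

Let $\cX_1\to\cX$ be the cover corresponding to
$U_1^p=H(\A_f^p)\cap\mathbf U_1^p$. Its supersingular locus $D_1$ is connected,
and by (e) the pullback $\cY_1$ of $\cY$ is trivial over $D_1$. By Lemma
\ref{lefschetz} for $\cX_1$, every connected component of $\cY_1$ has degree one.
So $\cY_1$ is trivial, which means that $\theta\rho'$ kills $\Ga(U_1^p)$.
\end{proof}

\section{The Stabilizer of a Vector}

We return to the group $G$. Fix $\varphi$, $\rho'$, $\theta$ and $\rho$ as in
Lemma \ref{lift}, and put $e=|F|$. The aim of this section is the following.

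\begin{prop}\label{stab}
Let $U=\prod_vU_v$ be an open subgroup of $U_0$. Then $\rho(\Ga_U\cap G_x)=F$.
\end{prop}

Given $\gamma\in\Ga_U$, we shall move $x$ to $\gamma x$ by an element of
$\ker\rho$ lying in a subgroup $\SU(W)$. Proposition \ref{ball} will show that
$\rho$ is continuous on this subgroup for the congruence topology, but it gives
no bound on the level. We therefore arrange that, at every finite place, the
motion is a product of $e$-th powers.

\subsection{The plane through two vectors}
Let $y$ be a vector with $q(y)=1$, over $K$ or over some $K_v$. Put
\[a=h(x,y),\qquad w=y-xa .\]
Then $w\perp x$ and $q(w)=1-\Nm(a)$. We call $y$ \emph{regular} if $q(w)\ne0$ and
$a$ generates a quadratic \'etale algebra $L$. In that case $\Pi=xL+wL$ is a
complex plane containing $y$. The formulas
\begin{equation}\label{eta}
\eta(y):\quad x\mapsto xa+w,\qquad w\mapsto-x\,q(w)+w\bar a
\end{equation}
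define an element $\eta(y)\in\SU(\Pi)$ with $\eta(y)x=y$. It depends continuously
on $y$.

Let $O_v$ be the ring of integers of $K_v$. Call a finite place $v$ \emph{good}
if $v\nmid2e$, the algebra $B_v$ is split, $\La_v$ is self-dual with stabilizer
$U_v$, and the residue field has more than $4e+1$ elements. Almost all places are
good. At a good place, a unipotent element of $U_v$ generates a procyclic group
whose order is prime to $e$, and so it is an $e$-th power in that group.

For a complex subspace $W\subset V\otimes K_v$, we say that $W$ \emph{joins} $x$
to $y$ if some product of $e$-th powers of elements of $\SU(W)\cap U_v$ sends $x$
to $y$. This property passes to larger complex subspaces.

\begin{lemma}\label{goodplaces}
Let $v$ be good and let $y\in\La_v$ be regular.
\begin{enumerate}[(i)]
\item If $q(w)$ and the discriminant of $a$ are units, then $\Pi$ joins $x$ to
$y$.
\item In any case, there are orthogonal vectors $z,z'\in\Pi^\perp$ with
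$q(z)q(z')\neq0$ such that $\Pi+zL+z'L$ joins $x$ to $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $R=O_v[a]$. In case (i), $R$ is \'etale and $xR+wR$ is self-dual. Its special
unitary group is isomorphic to $\SL_2(O_v)$, is contained in $U_v$, and contains
$\eta(y)$. It is generated by unipotent elements, which proves (i).

For (ii) we use the following observation twice. A direct summand of corank $r$
in a unimodular quadratic $O_v$-lattice of rank $m$ has reduction of rank at
least $m-2r$. If $m-2r\ge4$, it therefore represents every element of $O_v$, and
by Hensel's lemma the representing vectors contain a non-empty open subset of the
quadric.

The lattice $\La_v\cap x^\perp$ is unimodular of rank $4n\ge12$, and
orthogonality to $w$ defines a summand of corank $4$. So there is
$z\in\La_v\cap\Pi^\perp$ with $q(z)=-1$. Put $W_3=\Pi+zL$. For
$t\in O_v^\times$, let $g_t\in\SU(W_3)\cap U_v$ multiply $x\pm z$ by $t^{\pm1}$
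and fix $\{x,z\}^\perp$. Put $x_1=g_tx$. Then $h(x_1,y)=ca$ with
$c=(t+t^{-1})/2$. The element $1-c^2\Nm(a)$ is a unit for all but at most four
residue classes of $t$. We choose $t$ outside these classes and an $e$-th power,
so that $g_t$ is an $e$-th power in $\SU(W_3)\cap U_v$.

The Gram matrix of $x_1,y$ is now invertible over $R$. Hence there is
$\varepsilon_0\in x_1R+yR$ with $h(\varepsilon_0,x_1)=h(\varepsilon_0,y)=1$, and
the lattice $\La'=\La_v\cap\{x_1,y\}^\perp$ is unimodular of rank
$4(n-1)\ge8$. Let $\xi$ span the orthogonal complement of $x_1L+yL$ in $W_3$. The
vectors $u\in\La'$ with $h(u,\xi)\in L$ form a summand of corank $2$, which spans
$\xi L\oplus W_3^\perp$. It contains a vector $u$ with $q(u)=-q(\varepsilon_0)$.
The quadric defined by this equation is irreducible, so we may also assume that
the component $z'$ of $u$ in $W_3^\perp$ has $q(z')\ne0$.

Put $W=W_3+z'L$ and $\varepsilon=\varepsilon_0+u$. Then $\varepsilon$ is an
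isotropic vector of $W\cap\La_v$ with $h(\varepsilon,x_1)=h(\varepsilon,y)=1$.
Put $b=x_1-y$ and $\lambda=h(b,x_1)\in R$. Then $b\perp\varepsilon$ and
$\lambda+\bar\lambda=q(b)$. So the Eichler transformation
\[s\longmapsto s+\varepsilon\,h(b,s)-b\,h(\varepsilon,s)
-\varepsilon\lambda\,h(\varepsilon,s)\]
is a unipotent element of $\SU(W)\cap U_v$. It sends $x_1$ to $y$, and composing
it with $g_t$ proves (ii).
\end{proof}

At the remaining places we restrict $y$ to an open set. Choose a prime
$p\nmid|F'|$ which splits completely in $K$ and such that all places above it are
good. Fix one place $\p$ above $p$. Let $\Sigma$ consist of the places above $p$
and the finite places which are not good.

\begin{lemma}\label{badplaces}
For each $v\in\Sigma$ there is a non-empty open subset $\Omega_v$ of the orbit
$U_vx$ such that every $y\in\Omega_v$ has the following properties.
\begin{enumerate}[(i)]
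\item The vector $y$ is regular, and $\Pi$ joins $x$ to $y$.
\item If $v\mid p$, there are orthogonal vectors $z,z'\in\Pi^\perp$ such that
$W=\Pi+zL+z'L$ is complex of dimension $4$ and contains a self-dual lattice whose
stabilizer in $\SU(W)$ lies in $U_v$. For $v=\p$, the algebra $L$ is a ramified
field and $W$ has Witt index one. For the other $v\mid p$, the algebra $L$ is
split.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega_v$ be the set of regular $y\in U_vx$ for which $\eta(y)$ lies in a
small fixed open neighbourhood of $1$ in $U_v$. We take it so small that
$\exp(e^{-1}\log\eta(y))$ is defined and lies in $\SU(\Pi)\cap U_v$. Then (i)
holds.

For $v\mid p$ we impose two more open conditions. First, the trace-free part of
$a$ is a $K_v^\times$-multiple of an element $j\in\cB_v$ such that $j^2$ is a
uniformizer if $v=\p$, and a square unit if $v\neq\p$. Second, $w$ is a
$K_v^\times$-multiple of a vector $w_0\in\La_v$ with $q(w_0)$ a unit.

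The set $\Omega_v$ is not empty. Indeed, fix a trace-free $j$ and a vector
$w_0\perp x$ with $j^2q(w_0)\ne0$, subject to the conditions just stated if
$v\mid p$. Take $y=xa+w_0c$ of norm one, with $c\in K_v^\times$ close to $0$ and
$a\in K_v[j]\smallsetminus K_v$ close to $1$. By \eqref{eta}, $\eta(y)$ is close
to $1$.

Let $v\mid p$ and $y\in\Omega_v$. The lattice $\La_v\cap\{x,w_0\}^\perp$ is
self-dual of rank $n-1\ge2$ over $\cB_v$. So it contains orthogonal vectors $z,z'$
whose norms are any prescribed units. For $v=\p$, choose them so that
$q(w_0)q(z)q(z')$ is not a square; then $W$ has Witt index one. The
$O_v[j]$-span of $x,w_0,z,z'$ is a self-dual lattice in $W$. Its $\cB_v$-span is
an orthogonal summand of $\La_v$, so its stabilizer lies in $U_v$.
\end{proof}

\subsection{The global construction}
We now prove Proposition \ref{stab}.

\begin{proof}
Let $f\in F$. Since $\rho(C)=F$, the image of $\Ga_U$ in $U\times F$ is dense. So
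there is $\gamma\in\Ga_U$ such that $\rho(\gamma)=f$ and $y=\gamma x$ lies in
$\Omega_v$ for all $v\in\Sigma$. The vector $y$ is regular, and $L=K(a)$ is a CM
field.

Let $T$ be the finite set consisting of $v_0$, the places above $p$, and the
places $v\notin\Sigma$ to which Lemma \ref{goodplaces}(i) does not apply. For
each $v\in T$ choose an orthogonal pair $z_v,z'_v$ in $\Pi^\perp\otimes K_v$ as
follows. At the places above $p$ use Lemma \ref{badplaces}(ii), and at the other
finite places use Lemma \ref{goodplaces}(ii). At $v_0$ choose the pair so that
its $L$-span together with $\Pi$ has signature $(3,1)$.

By weak approximation, choose $z\in\Pi^\perp$ close to all the $z_v$, and then
$z'\in\Pi^\perp\cap z^\perp$ close to all the $z'_v$. Put
\[W=\Pi+zL+z'L,\qquad H=\SU(W).\]
After scaling by elements of $K_v$ close to $1$, the pair $z,z'$ has the same
Gram matrix as $z_v,z'_v$. It is therefore the image of that pair under an
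element of $G(K_v)$ which fixes $\Pi$ and is close to $1$. For finite $v$ we may
assume that this element lies in $U_v$. Hence $W\otimes K_v$ has the properties
of the local space chosen at $v$. We conclude:
\begin{enumerate}[(1)]
\item $W$ and $p$ satisfy the hypotheses of Proposition \ref{ball}, with
$P\subset\prod_{v\mid p}U_v$;
\item for every finite $v$ there is a product $\eta_v$ of $e$-th powers in
$H(K_v)\cap U_v$ with $\eta_vx=y$.
\end{enumerate}

By (1) and Proposition \ref{ball}, $\rho$ is trivial on a congruence subgroup of
$H(K)$. By strong approximation for $H$, the restriction of $\rho$ to
$\Ga_U\cap H$ extends to a continuous homomorphism
\[\psi:\prod_v\bigl(H(K_v)\cap U_v\bigr)\longrightarrow F .\]
It factors through finitely many factors. By (2), it kills $\eta_f=(\eta_v)_v$.

The ad\`ele $\eta(y)^{-1}\eta_f$ fixes $x$. The stabilizer $H_x$ is the special
unitary group of a space of signature $(2,1)$ at $v_0$, so it satisfies strong
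approximation. Hence there is $s\in H_x(K)$ such that $\eta=\eta(y)s$ lies in the
open set $\ker\psi$. Then $\eta\in\Ga_U$, $\rho(\eta)=1$ and $\eta x=y$. The
element $\eta^{-1}\gamma$ lies in $\Ga_U\cap G_x$, and $\rho$ maps it to $f$.
\end{proof}

\section{The Congruence Kernel}

In this section we prove Theorem \ref{main}. Put $E=\widehat G/C^+$.

\begin{lemma}\label{central}
The group $C/C^+$ is central in $E$ and has order at most two.
\end{lemma}

\begin{proof}
Let $C_x$ be the intersection of $C$ with the closure of $G_x(K)$ in
$\widehat G$. Let $\varphi:C\to F$ be any finite quotient of $C/C^+$. By
Proposition \ref{stab}, the closure of $\Ga_U\cap G_x$ maps onto $F$ for all
small $U=\prod U_v$. These closures are compact, and their intersection lies in
$C_x$. Hence $\varphi(C_x)=F$. As $\varphi$ is arbitrary, $C=C^+C_x$.

The reflection which negates $x$ and fixes $x^\perp$ is a non-central element of
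$G(K)$. It commutes with $G_x(K)$, so it acts trivially on $C/C^+$. By (F1) the
whole of $G(K)$ acts trivially, and by density so does $\widehat G$. Now apply
(F2).
\end{proof}

It remains to show that the metaplectic quotient is also accounted for by
involutions.

\begin{lemma}\label{meta}
The group $C/C^+$ is trivial.
\end{lemma}

\begin{proof}
Suppose that it has order two, and apply \S3 to $\varphi:C\to C/C^+$. We obtain
$\rho$, $U$, a prime $\p\mid p$, and a subgroup $H=\SU(W)$ as in (1) above. The
kernel of $\rho$ defines a continuous splitting $s$ of $E$ over $U$. By
Proposition \ref{ball}, the subgroup $\Ga(U_1^p)$ of $H(K)\subset E$ lies in
$s(U)$ for some $U_1^p$. So the closure of $H(K)$ in $E$ is
$H(K)\,s(P\times U_1^p)$, and it maps isomorphically onto $H(\A_f)$. This gives a
splitting $\sigma$ of $E$ over $H(K_\p)$ which agrees with $s$ on the stabilizer
of the self-dual lattice. We show that this is impossible.

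First, $E$ does not split over $G(K_\p)$. Otherwise, since $G(K_\p)$ is perfect,
its lift would be normal in $E$. The quotient would be a central extension of
$G(\A_f^{\p})$ which splits over $G(K)$, and so is trivial by (F2). Then $E$
would be trivial, whereas $G(K)$ is perfect and dense in $E$. Hence $E$ restricts
on $G(K_\p)=\Sp_{2n+2}(\Q_p)$ to the metaplectic double cover \cite{Mo}.

Let us recall how this cover behaves on a long root subgroup $\SL_2(\Q_p)$. The
upper and lower unipotent subgroups have unique splittings $\tilde u^\pm$. Put
\[\tilde w(t)=\tilde u^+(t)\,\tilde u^-(-t^{-1})\,\tilde u^+(t),\qquad
\tilde d(t)=\tilde w(t)\,\tilde w(1)^{-1}.\]
Then $\tilde d(t)\tilde d(t')=(t,t')\,\tilde d(tt')$, where $(\cdot\,,\cdot)$ is
the Hilbert symbol.

Write $L_\p=\Q_p(j)$ with $j^2=\varpi$ a uniformizer. We may identify $\cB_\p$
with $M_2(\Z_p)$ so that $j=E_{21}+\varpi E_{12}$, where the $E_{il}$ are the
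matrix units. The self-dual lattice in $W_\p$ contains isotropic vectors
$f_1,f_2$ with $h(f_1,f_2)=1$. The group $\SL_2(\Q_p)$ embeds in $H(K_\p)$ by
acting on the basis $f_1,\ f_2j^{-1}$ of the plane which they span.

Under Morita equivalence $G(K_\p)$ is the symplectic group of $V_\p E_{11}$. The
span of $f_1,f_2$ corresponds to the orthogonal sum of the two unimodular planes
\[\langle f_1E_{11},\,f_2E_{21}\rangle\qquad\text{and}\qquad
\langle f_1E_{21},\,f_2E_{11}\rangle .\]
These give two long root subgroups, whose preimages in $E$ commute, and $U_\p$
contains $\SL_2(\Z_p)\times\SL_2(\Z_p)$. In these bases our copy of $\SL_2(\Q_p)$
embeds by
\[u^+(t)\mapsto\bigl(u^+(\varpi t),u^+(t)\bigr),\qquad
u^-(t)\mapsto\bigl(u^-(\varpi^{-1}t),u^-(t)\bigr).\]

Let $t\in\Z_p^\times$ be a non-square, and let $g=\mathrm{diag}(t,t^{-1})$ in this
copy. It preserves the self-dual lattice. Since $p$ is odd, $\Z_p$ and $\Q_p$ are
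$2$-divisible, so $s$ and $\sigma$ agree with the unique splittings on unipotent
subgroups. Using subscripts for the two factors, we get
$s(g)=\tilde d_1(t)\tilde d_2(t)$ and
\[\sigma(g)=\tilde w_1(\varpi t)\,\tilde w_1(\varpi)^{-1}\,\tilde d_2(t)
=\tilde d_1(\varpi t)\,\tilde d_1(\varpi)^{-1}\,\tilde d_2(t)
=(t,\varpi)\,s(g).\]
But $(t,\varpi)=-1$, so $\sigma(g)\neq s(g)$. This is the required contradiction.
\end{proof}

Thus $C=C^+$, and Theorem \ref{main} is proved.

\section{Odd Quotients, Goodness and Grothendieck Closure}

Let $\Ga=\Ga_U$ be a congruence subgroup. We have the exact sequence
\[1\longrightarrow C\longrightarrow\widehat\Ga\longrightarrow U\longrightarrow1.\]

\begin{proof}[Proof of Corollary \ref{odd}]
By Theorem \ref{main}, $C$ has trivial image in every group of odd order. This is
(i). Its image in an abelian group is generated by involutions, which gives (iii).

By (i), the pro-$\ell$ completion of $\Ga$ is the maximal pro-$\ell$ quotient of
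$U$. For almost all $v$ the group $U$ has the perfect group $\Sp_{2n+2}(O_v)$ as
a direct factor, and these factors die in that quotient. At each of the remaining
places $v\nmid\ell$, an open subgroup dies as well. So the quotient is an image
of a compact $\ell$-adic analytic group, which proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{good}]
Take $\Ga$ torsion-free. By (F2) the group $C$ is non-trivial, so by Theorem
\ref{main} it contains an involution. Hence $\widehat\Ga$ has infinite
cohomological dimension at $2$, while $\Ga$ has finite cohomological dimension.
So $\Ga$ is not good. Goodness is a commensurability invariant \cite{GJZ}, and
(i) follows.

For (ii), a faithful algebraic representation shows that
$Cl_\Z(\Ga)\subset\pi^{-1}(\Ga)=C\rtimes\Ga$. The reverse inclusion is the
argument of \cite{Lub1} (see also \cite[\S5]{LV}). Let $M$ be an integral
representation of $\Ga$. By super-rigidity, it agrees on a finite index subgroup
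$\Ga'$ with a rational representation of the restriction of scalars of $G$ to
$\Q$. Write $c\in C$ as $\gamma c'$ with $\gamma\in\Ga$ and
$c'\in\widehat{\Ga'}$. Then $c'$ acts on $\widehat M$ through
$\pi(c')=\gamma^{-1}\in G(K)$. So $c'$ preserves
$\widehat M\cap(M\otimes\Q)=M$, and so does $c$.
\end{proof}

\begin{remark}
By \cite[\S5]{LV}, the space $Cl_\Z(\Ga)/\Ga$ is compact, and it is finite
exactly when $C$ is finite. Theorem \ref{main} does not settle this alternative,
since an infinite profinite group may be generated by involutions. The proof does
locate the difficulty. The only obstruction to extending a cover in Lemma
\ref{extend} is its monodromy of order two at the singular points. For the
metaplectic cover this monodromy is non-trivial but central. We do not know
whether it can be non-central in some other finite quotient of $C$.
\end{remark}

\end{document}
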